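\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\oS}{\overline{S}}

\begin{document}

\title[Random product sets at every density]{On the size of product sets of random sets at every density}
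\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be obtained by keeping each of the integers $1,\dots,N$ independently with probability $\alpha$. Mastrostefano found the exact range of $\alpha$ in which $|AA|\sim|A|^2/2$. We prove an asymptotic formula for $|AA|$, valid with probability $1-o(1)$, for every $\alpha\le1$ with $N\alpha\to\infty$. At Mastrostefano's threshold the ratio $2|AA|/|A|^2$ falls from $1$ to $0$ along a Gaussian profile. At higher densities the formula contains a periodic function of $\log(\alpha^{-2}\log N)/\log2$. The case $\alpha=1$ is an asymptotic formula for the multiplication table problem, a result announced by Green and Sawhney.
\end{abstract}

\maketitle

\section{Introduction}
Write $[N]:=\{1,\dots,N\}$. For $\alpha\in(0,1]$, a random set in $B(N,\alpha)$ is a set $A\subset[N]$ which contains each element of $[N]$ with probability $\alpha$, independently of the others. We study the size of
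$$AA:=\{ab:a,b\in A\}$$
as $N\to\infty$, with $\alpha$ allowed to depend on $N$. If $N\alpha$ is bounded, then $|AA|=(|A|^2+|A|)/2$ with probability $1-o(1)$, by \cite[Proposition 1.1]{M}. We therefore always assume that $N\alpha\to\infty$, so that $|A|\sim N\alpha$. For random variables, $\sim$ means that the ratio tends to $1$ in probability.

Cilleruelo, Ramana and Ramar\'e \cite{CRR} showed that $|AA|\sim|A|^2/2$ when $\alpha=o((\log N)^{-1/2})$. Mastrostefano \cite[Theorem 1.5]{M} then found the precise range.
\begin{prop}\label{mastro}
We have $|AA|\sim|A|^2/2$ if and only if
\begin{equation}\label{ratio}
\frac{\log(\alpha^2(\log N)^{\log4-1})}{\sqrt{\log\log N}}
\end{equation}
tends to $-\infty$.
\end{prop}
At the other extreme, $\alpha=1$, we meet the multiplication table problem of Erd\H{o}s. Ford \cite[Corollary 3]{F1} determined the order of $M(N):=|[N][N]|$.
\begin{prop}\label{ford}
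With $\delta=1-(1+\log\log2)/\log2$, we have
$$M(N)\asymp\frac{N^2}{(\log N)^{\delta}(\log\log N)^{3/2}}.$$
\end{prop}
Two recent papers concern related questions. Ford, Gabdullin and Pratt \cite{FGP} found the order of magnitude of the number of integers with at least $r$ divisors in $(y,2y]$, for $r$ up to $(\log y)^{\log4-1-\eps}$; here the role of $r$ is played by $\alpha^{-2}$. Green and Sawhney \cite{GS} proved an asymptotic formula for the permutation analogue of the multiplication table problem, and announced one for $M(N)$ itself. These results leave the following question.

\emph{What is the asymptotic size of $|AA|$ between the threshold of Proposition \ref{mastro} and $\alpha=1$?}

We answer it in the whole range. Throughout the paper,
\begin{gather*}
X:=\log N,\qquad L:=\log\log N,\qquad h:=\log(1/\alpha^2),\\
\kappa:=\frac{L+h}{\log2},\qquad\lambda:=\frac{\kappa}{L},\qquad\lambda_0:=\frac1{\log2},\qquad Q(\lambda):=\lambda\log\lambda-\lambda+1.
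\end{gather*}
Thus $2^\kappa=X/\alpha^2$, $\lambda\ge\lambda_0$ and $Q(\lambda_0)=\delta$.

\begin{thm}\label{main}
There are positive continuous functions $F$ on $[\lambda_0,2)\times\R/\Z$ and $G$ on $(0,1]\times\R/\Z$ with the following property. Let $A$ be a random set in $B(N,\alpha)$, with $N\alpha\to\infty$.
\begin{itemize}
\item[(i)] If $\liminf\lambda\ge2$, then
$$|AA|\sim\frac{|A|^2}{2}\sum_{0\le k\le\kappa}e^{-2L}\frac{(2L)^k}{k!}.$$
\item[(ii)] If $\limsup\lambda<2$ and $\alpha\to0$, then
$$|AA|\sim F(\lambda,\kappa)\,\frac{N^2\log(1/\alpha^2)}{(\log N)^{Q(\lambda)}(\log\log N)^{3/2}}.$$
\item[(iii)] If $\liminf\alpha>0$, then
$$|AA|\sim G\Big(\alpha,\frac{\log\log N}{\log2}\Big)\frac{N^2}{(\log N)^{\delta}(\log\log N)^{3/2}}.$$
\end{itemize}
The same formulae hold for $\E[|AA|]$, with $N\alpha$ in place of $|A|$.
\end{thm}
Every sequence of pairs $(N,\alpha)$ has a subsequence in one of these three cases, so no range of $\alpha$ is left out.

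To describe $F$, let $y_1>y_2>\cdots$ be a Poisson process on $(0,2)$ of intensity $\lambda\,dy/y$. Given this process, let $\mu$ be the law of $\sum_j\epsilon_jy_j$, with $\epsilon_j$ independent and uniform in $\{0,1\}$, and put
\begin{equation}\label{defY}
f(x):=\liminf_{\eps\to0}\frac{\mu([x-\eps,x+\eps])}{2\eps},\qquad Y:=f(1)\one_{\sum_jy_j\le2}.
\end{equation}
Write $\bE_\lambda$ for the mean over the process, and let
$$s_\ell:=\frac{\log\lambda+2\pi i\ell}{\log2},\qquad\mathfrak S(s):=\prod_p\Big(1-\frac1p\Big)^{2^s}\sum_{j\ge0}\frac{(j+1)^s}{p^j}.$$
We shall see that, for $\lambda_0<\lambda<2$,
\begin{equation}\label{formulaF}
F(\lambda,\theta)=\frac{2^{\lambda-1}e^{\gamma\lambda}}{(\lambda\log2-1)\sqrt{2\pi\lambda}\,\log2}\sum_{\ell\in\Z}\frac{\pi\,\mathfrak S(s_\ell)\,\bE_\lambda[Y^{s_\ell}]}{\sin\pi s_\ell}\,e^{-2\pi i\ell\theta}.
\end{equation}
Continuity then determines $F(\lambda_0,\theta)$. A similar expression for $G$ is given in Section \ref{secdense}.

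The first corollary contains Proposition \ref{mastro} as the case $x=-\infty$.
\begin{cor}\label{window}
If \eqref{ratio} tends to $x\in[-\infty,+\infty]$, then, in probability,
$$\frac{|AA|}{|A|^2/2}\longrightarrow\frac1{\sqrt{2\pi}}\int_{x/(\sqrt2\log2)}^{+\infty}e^{-t^2/2}\,dt.$$
\end{cor}
\begin{cor}\label{table}
We have $M(N)\sim G(1,L/\log2)\,N^2(\log N)^{-\delta}(\log\log N)^{-3/2}$.
\end{cor}

\begin{rmk}
Corollary \ref{table} is the result announced in \cite{GS}, and we claim no priority for it. The structure of our answer, in which independent contributions of the small and the large primes are combined through a Poisson law, is the one found in \cite{GS} for permutations. Our proof uses no result of that paper. The barrier condition on the prime factors, which produces the exponent $3/2$, is due to Ford \cite{F1}. A Gaussian transition like that of Corollary \ref{window} is known for integers with a divisor in a very short interval \cite[Chapter 2]{HT}. We obtain no rate of convergence, and we do not decide whether $F$ and $G$ are non-constant in their second variable; the analogous question is left open in \cite{GS}.
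\end{rmk}

\section{Notations and preliminaries}
\subsection{Notations}
The symbols $O$, $\ll$, $\asymp$ have their usual meaning, $p$ denotes a prime, and $\gamma$ is Euler's constant. We write $\tau(n)$ and $\omega(n)$ for the number of divisors and of distinct prime factors of $n$, and
$$\tau_N(n):=\#\{(a,b)\in[N]^2:ab=n\},\qquad\Delta_w(m;x):=\#\{d\mid m:x-w\le\log d\le x\}.$$
For integers $j\ge0$ put $\phi(j):=1-(1-\alpha^2)^j$, with $\phi(0)=0$. This function is non-decreasing and subadditive, $\phi(j)\le\min(1,\alpha^2j)$, and $\phi(j)/\alpha^2$ is non-increasing in $\alpha$.

For a locally finite set of points $t_i\ge0$, which we call a \emph{configuration}, we put
$$\nu(t):=\#\{i:t_i\le t\},\qquad S(t):=\nu(t)\log2-t.$$

\subsection{Preliminaries}
We use the prime number theorem in the forms
\begin{equation}\label{pnt}
\sum_{p\le x}\log p=x+O\Big(\frac{x}{\log^22x}\Big),\qquad\sum_{p\le x}\frac1p=\log\log x+c_0+O\Big(\frac1{\log^{11}x}\Big),
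\end{equation}
and the following consequence of Mertens' estimate: for every interval $I$ of length $D$,
\begin{equation}\label{mertens}
\sum_{\log p\in I}\frac{\log p}{p}\ll1+D.
\end{equation}
We also need the theorems of Hardy--Ramanujan and Sathe--Selberg (see \cite{T}). Uniformly for $j\ge0$ and $x\ge3$,
\begin{equation}\label{HR}
\#\{n\le x:\omega(n)=j+1\}\ll\frac{x}{\log x}\frac{(\log\log x+O(1))^j}{j!},
\end{equation}
and the left-hand side is asymptotic to $x(\log\log x)^j/(j!\log x)$ when $j\sim\log\log x$.

\begin{lem}\label{barrier}
Take $n$ independent uniform points in $[0,D]$. Let $a\ge0$ and $a':=a-S(D)\ge0$, and let $q$ be the probability that $S\le a$ on $[0,D]$. Then $q\ll(a+1)(a'+1)/(n+1)$. If $n,a,a'>0$, then
$$q=1-\exp\Big(-\frac{2aa'}{n\log^22}\Big)+O\Big(\frac{a+a'}{n}\Big).$$
\end{lem}
\begin{proof}
The formula is \cite[Theorem 1]{F2}, with $u=a/\log2$, $v=D/\log2$ and $w=a'/\log2$. The upper bound follows from it, since $q$ increases with $a$.
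\end{proof}

The next lemma is a weak form of the Hausdorff--Young inequality on the binary cube. It goes back to Kane and Tao \cite{KT}, and the sharp form is in \cite{CKS}.
\begin{lem}\label{cube}
For $g:\{0,1\}^J\to\mathbb C$ let $\hat g(\theta)=\sum_\sigma g(\sigma)e^{2\pi i\sigma\cdot\theta}$ on $(\R/\Z)^J$. If $n\ge3$ is an integer and $n/q=n-7/6$, then $\|\hat g\|_n\le\|g\|_q$.
\end{lem}
\begin{proof}
We first show that $\|\hat g\|_4\le\|g\|_{3/2}$. By Minkowski's inequality and induction we may take $J=1$. Put $x=|g(0)|^{3/2}$ and $y=|g(1)|^{3/2}$, normalised so that $x+y=1$. As $xy\le1/4$,
$$\|\hat g\|_4^4=x^{8/3}+y^{8/3}+4(xy)^{4/3}\le\tfrac13(x^2+y^2)+\tfrac23(x^3+y^3)+\tfrac83xy=1.$$
Riesz--Thorin interpolation with $\|\hat g\|_2=\|g\|_2$ now gives the case $n=3$. For $n\ge4$, interpolation with $\|\hat g\|_\infty\le\|g\|_1$ gives the inequality with $n/q=n-4/3$, which is stronger.
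\end{proof}

\section{Reduction to the mean and proof of the corollaries}
Define
$$\cE=\cE(\alpha):=\sum_{n\le N^2}\phi(\lfloor\tau_N(n)/2\rfloor).$$
The $n$-th term is the probability that $n$ is a product of two distinct elements of $A$. Hence $\E[|AA|]=\cE+O(N\alpha)$. Moreover,
\begin{equation}\label{mono}
\cE(\alpha)/\alpha^2\ \text{ is non-increasing in $\alpha$, and at most }N^2/2.
\end{equation}
\begin{lem}\label{conc}
If $N\alpha\to\infty$ and $\cE/(N\alpha)\to\infty$, then $|AA|\sim\E[|AA|]\sim\cE$.
\end{lem}
\begin{proof}
Let $D_a$ be the number of elements of $AA$ which disappear when $a$ is removed from $A$. Then $D_a\le|A|$ and $\sum_aD_a\le2|AA|$. The Efron--Stein inequality \cite[Theorem 3.1]{BLM} gives
$$\mathrm{Var}(|AA|)\le\E\Big[\sum_aD_a^2\Big]\le2\,\E\big[|A|\,|AA|\big]\ll N\alpha\big(\mathrm{Var}(|AA|)+\cE^2\big)^{1/2}.$$
So the variance is $o(\cE^2)$, and Chebyshev's inequality applies.
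\end{proof}
The three main terms in Theorem \ref{main} are $\gg\min(N^2\alpha^2,N^2/X)$. By Lemma \ref{conc}, it is therefore enough to prove the theorem for $\cE$.

\begin{proof}[Proof of Corollaries \ref{window} and \ref{table}]
The quantity \eqref{ratio} equals $(2L-\kappa)(\log2)/\sqrt L$. In case (i), Corollary \ref{window} is thus the central limit theorem for a Poisson variable of mean $2L$. In cases (ii) and (iii) we have $x=+\infty$, and the ratio tends to $0$ because $\alpha^{-2}X^{-Q(\lambda)}=X^{-2Q(\lambda/2)}$. Corollary \ref{table} is the case $\alpha=1$ of (iii).
\end{proof}

\section{The basic set up and a proof sketch}
\subsection{Passing to independent primes}
We remove one prime factor, chosen with weight $\log p$, and represent the cofactor by independent primes. Both devices are in the spirit of Arratia \cite{A}.
\begin{lem}\label{removal}
Uniformly in $\alpha$,
$$\cE=\frac{N^2}{2X}\int_0^\infty e^{-w}\sum_{m\le N^2}\frac{\phi(\Delta_w(m;X))}{m}\,dw+O\Big(\frac{N^2}{X}\Big).$$
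\end{lem}
\begin{proof}
Since $\sum_{n\le N^2}|2X-\sum_{p\mid n}\log p|\ll N^2$, we have
$$\cE=\frac1{2X}\sum_{mp\le N^2}\phi(\lfloor\tau_N(mp)/2\rfloor)\log p+O(N^2/X).$$
The terms with $p\mid m$ contribute $O(N^2/X)$. If $p\nmid m$, exactly one factor in each factorisation of $mp$ divides $m$. So $\tau_N(mp)=2\Delta_w(m;X)$ with $w=\log(N^2/(mp))$. As $\phi(\Delta_w(m;X))$ is bounded and monotone in $w$, partial summation and \eqref{pnt} show that the sum over $p$ is
$$\frac{N^2}{m}\int_0^\infty e^{-w}\phi(\Delta_w(m;X))\,dw+O\Big(\frac{N^2}{m\log^2(2N^2/m)}\Big).$$
These error terms add up to $O(N^2)$.
\end{proof}
Define $c(r)\ge0$ by $\sum_rc(r)r^{-s}=\exp(\sum_p\sum_{j\ge2}p^{-js}/j)$, which converges for $\Re s>1/2$. Multiplying by $\exp(\sum_pp^{-s})$ gives $\zeta(s)$, so
\begin{equation}\label{identity}
\sum_{k\ge0}\frac1{k!}\sum_{rp_1\cdots p_k=m}c(r)=1\qquad(m\ge1).
\end{equation}
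Let $p(t)$ be the least prime $p$ with $\sum_{p'\le p}1/p'\ge t$, and put $\cL:=\sum_{p\le N^2}1/p$. Each prime $p$ is the value of $p(t)$ on an interval of length $1/p$. By \eqref{pnt},
\begin{equation}\label{quantile}
\cL=L+\log2+c_0+O(X^{-11}),\qquad\log p(t)=e^{t-c_0}+O(e^{-10t}),\qquad\log p(t)\asymp e^t.
\end{equation}
Under $\PP_k$, let $t_1,\dots,t_k$ be independent and uniform in $[0,\cL]$. Put $p_i=p(t_i)$, $p_I=\prod_{i\in I}p_i$ and $m=rp_1\cdots p_k$, and define
$$R_k=R_k(r,w):=\E_k\big[\one_{m\le N^2}\,\phi(\Delta_w(m;X))\big],\qquad\langle R\rangle:=\sum_r\frac{c(r)}r\int_0^\infty e^{-w}R(r,w)\,dw.$$
Lemma \ref{removal} and \eqref{identity} give
\begin{equation}\label{master}
\cE=\frac{N^2}{2X}\sum_{L/10\le k\le3L}\frac{\cL^k}{k!}\langle R_k\rangle+O(N^2X^{-1/2}),
\end{equation}
where the other values of $k$ were bounded using $R_k\le1$ and $Q(1/10),Q(3)>1/2$. From now on $L/10\le k\le3L$, and we drop the subscript from $\Delta_w$.

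\subsection{Sketch of the argument}
On average, $\alpha^2\Delta(m;X)$ has size $2^{k-\kappa}$. So in cases (ii) and (iii) the terms of \eqref{master} which matter have $k=\kappa+O(1)$. If the walk $S$ rises well above $h$, the divisors of $m$ form clusters of many more than $\alpha^{-2}$ elements, and such $m$ contribute little (Section \ref{secupper}).

When $S$ stays below $h+O(1)$, we split the prime factors into small, medium and large ones. The small primes determine the shape of a cluster, measured by a quantity $Z$. The medium primes make many copies of this cluster, which rarely overlap. The large primes determine the density $Y$ of these copies near $N$. By a Poisson approximation (Section \ref{secpoisson}), the mean of $\phi(\Delta)$ is then close to that of $1-\exp(-2^{k-\kappa}ZY)$ (Section \ref{seclimit}). The last two sections carry out the sum over $k$.

\section{The upper bounds}\label{secupper}
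Put $\oS:=\max_{[0,\cL]}S$ and $\beta:=k\log2-\cL$. Under $\PP_k$ we have $S(\cL)=\beta$, and $e^\beta\asymp2^k/X$. For $b\ge\max(0,\beta)$ let
$$\Xi(b):=\frac{(b+1)(b-\beta+1)}{L}.$$
We often use the following identity, valid for $g\ge0$, and we refer to it as \emph{deleting a point}:
$$\E_k\Big[\sum_ig\big(t_i;\{t_j\}_{j\ne i}\big)\Big]=\frac k\cL\,\E_{k-1}\Big[\int_0^\cL g\big(t;\{t_j\}_j\big)\,dt\Big].$$
Here $k/\cL\ll1$. Removing a point lowers $S(t)$ by $0$ or $\log2$, so it preserves the event $\oS\le b$.

\begin{lem}\label{occupation}
For $k'\in\{k,k-1,k-2\}$, $b\ge\max(0,\beta)$ and $0\le t\le\cL$, we have
$$\PP_{k'}(\oS\le b)\ll\Xi(b),\qquad\E_{k'}\big[e^{S(t)-b};\oS\le b\big]\ll\frac{\Xi(b)}{(1+\min(t,\cL-t))^{3/2}}.$$
\end{lem}
\begin{proof}
The first bound is Lemma \ref{barrier}. It implies the second if $\min(t,\cL-t)\le1$. Otherwise put $\vartheta=t/\cL$, condition on $\nu(t)=j$, and let $x_j=b+t-j\log2$. Applying Lemma \ref{barrier} on both sides of $t$, we bound the mean by a constant times
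$$L\,\Xi(b)\sum_{j:\,x_j\ge0}e^{-x_j}(x_j+1)^2\binom{k'}{j}\frac{\vartheta^j(1-\vartheta)^{k'-j}}{(j+1)(k'-j+1)}.$$
The last two factors together equal
$$\frac{1}{(k'+1)(k'+2)\vartheta(1-\vartheta)}\binom{k'+2}{j+1}\vartheta^{j+1}(1-\vartheta)^{k'-j+1}\ll\frac1{L\,(L\vartheta(1-\vartheta))^{3/2}},$$
by the usual bound for binomial probabilities. The remaining sum over $j$ is $O(1)$.
\end{proof}

\begin{lem}\label{twobounds}
Let $D_0:=1+w+\log r$ and $b\ge\max(0,\beta)$. Then
\begin{align}
\E_k[\Delta(m;X);\oS\le b]&\ll\tau(r)D_0\,e^{\beta}\,\Xi(b),\label{first}\\
\PP_k(\Delta(m;X)>0,\ b-1<\oS\le b)&\ll D_0\,e^{\beta-b}\,\Xi(b).\label{second}
\end{align}
\end{lem}
\begin{proof}
For a set $I$ of indices and $D\ge1$ we have
\begin{equation}\label{trick}
\one_{X-D\le\log p_I\le X}\le\frac{2D}X+\frac2X\sum_{i\in I}(\log p_i)\one_{X-D\le\log p_I\le X},
\end{equation}
as one sees by separating the cases $D\ge X/2$ and $D<X/2$. If the other points and $D$ are fixed, the integral of the $i$-th summand over $t_i$ is $O(D)$, by \eqref{mertens}.

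Now $\Delta(m;X)$ is at most $\tau(r)$ times the number of $I$ with $X-D_0\le\log p_I\le X$. We sum \eqref{trick} over $I$, delete $t_i$ and apply Lemma \ref{occupation}. This gives \eqref{first}.

For \eqref{second}, let $0\le t\le\cL+1$ and $D(t):=D_0+\sum_{t_i\le t}\log p_i$. If $\Delta(m;X)>0$, there is a set $I\subset\{i:t_i>t\}$ with $X-D(t)\le\log p_I\le X$. There are $2^{k-\nu(t)}\asymp Xe^{\beta-S(t)-t}$ candidates for $I$. Removing a point $t_i>t$ changes neither $S(t)$ nor $D(t)$, so the same argument gives
$$\E_k\big[e^{2(S(t)-b)};\Delta>0,\ \oS\le b\big]\ll e^{\beta-b}\sum_{k'=k-1}^{k}\E_{k'}\big[D(t)e^{-t}e^{S(t)-b};\oS\le b\big].$$
We have $D(t)e^{-t}\ll D_0+\sum_{t_i\le t}e^{t_i-t}$. After deleting one more point, the right-hand side is
$$\ll D_0\,e^{\beta-b}\sum_{k'=k-2}^k\E_{k'}\big[e^{S(t)-b};\oS\le b\big].$$
By Lemma \ref{occupation}, its integral over $[0,\cL+1]$ is $\ll D_0e^{\beta-b}\Xi(b)$. Finally, $S$ decreases with slope $-1$, so $\oS>b-1$ implies $\int_0^{\cL+1}e^{2(S(t)-b)}dt\ge e^{-4}$.
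\end{proof}

\begin{prop}\label{upper}
Let $u:=\beta-h=(k-\kappa)\log2+O(1)$. For $v\ge\max(0,-u)$ we have
\begin{equation}\label{tail}
\PP_k(\Delta(m;X)>0,\ \oS>\beta+v)\ll D_0\frac{h+1}L(1+|u|)(1+v)^2e^{-v}.
\end{equation}
Moreover,
\begin{equation}\label{dominate}
R_k\ll\tau(r)D_0\frac{h+1}L(1+|u|)^3\min(1,e^u).
\end{equation}
\end{prop}
\begin{proof}
For \eqref{tail}, sum \eqref{second} over $b=\beta+v+j$ with $j\ge1$. For \eqref{dominate}, take $v=\max(0,-u)$ in \eqref{tail}. On the event $\oS\le\beta+v$, use $\phi(\Delta)\le\alpha^2\Delta$ and \eqref{first} if $u\le0$, and use $\phi\le1$ and Lemma \ref{occupation} if $u>0$.
\end{proof}

\section{The Poisson approximation}\label{secpoisson}
The following lemma is deterministic. It is essential that its error term does not depend on $J$.
\begin{lem}\label{poisson}
Let $g_N:\R\to[0,1]$ converge to $\rho$ in the weak-$*$ topology of $L^\infty$. For $y\in\R^J$ and $\sigma\in\{0,1\}^J\setminus\{0\}$, put
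$$\rho_\sigma:=\rho(1-\sigma\cdot y),\qquad\Lambda:=\sum_{\sigma\ne0}\rho_\sigma,\qquad\eta:=\max_{\sigma\ne0}\rho_\sigma.$$
Then, for every integer $K\ge1$ and every non-negative $\psi\in L^1(\R^J)$,
$$\limsup_N\bigg|\int\psi(y)\Big(\prod_{\sigma\ne0}\big(1-g_N(1-\sigma\cdot y)\big)-e^{-\Lambda}\Big)dy\bigg|\le\int\psi(y)\,\eps_K(\Lambda,\eta)\,dy,$$
where $\eps_K(\Lambda,\eta):=\min\{1,\,2\Lambda^K/K!+C_K(1+\Lambda)^K\eta^{1/6}\}$ and $C_K$ depends only on $K$.
\end{lem}
\begin{proof}
Passing to a subsequence, we may assume that $\prod_{\sigma\in U}g_N(1-\sigma\cdot y)$ has a weak-$*$ limit $\rho_U(y)$ for every set $U$ of non-zero vectors of the cube. Clearly $0\le\rho_U\le\rho_V$ if $V\subset U$. If $U$ is linearly independent, then $\rho_U=\prod_{\sigma\in U}\rho_\sigma$. Indeed, the forms $1-\sigma\cdot y$ are then part of a system of coordinates, and products of functions of one coordinate span a dense subspace of $L^1$.

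The Bonferroni inequalities pass to weak-$*$ limits. So it suffices to show that, almost everywhere and for $j\le K$,
$$\sum_{|U|=j}\rho_U=\frac{\Lambda^j}{j!}+O_K\big((1+\Lambda)^K\eta^{1/6}\big).$$
This holds with $\prod_{\sigma\in U}\rho_\sigma$ in place of $\rho_U$, since tuples with a repeated entry contribute $O_K(\eta(1+\Lambda)^K)$ to $\Lambda^j$. It remains to bound the contribution of the dependent sets $U$ to both sums.

For such a set choose a basis $V\subset U$ and an element $\sigma^*\in U\setminus V$. Let $C$ be the minimal dependent subset of $V\cup\{\sigma^*\}$, and let $n=|C|$. We have $n\ge3$, because distinct non-zero vectors of the cube are not proportional. Removing any element of $C$ from $V\cup\{\sigma^*\}$ leaves an independent set. The geometric mean of the $n$ resulting bounds gives
$$\max\Big(\rho_U,\prod_{\sigma\in U}\rho_\sigma\Big)\le\prod_{\sigma\in V\setminus C}\rho_\sigma\prod_{\sigma\in C}g(\sigma),\qquad g(\sigma):=\rho_\sigma^{1-1/n},\quad g(0):=0.$$
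The span of $V$ contains at most $2^{|V|}$ vectors of the cube. So $C$ and $V\setminus C$ determine $U$ up to $O_K(1)$ choices. The sum over $V\setminus C$ contributes a factor at most $(1+\Lambda)^{K-n}$.

By Cramer's rule, the elements of $C$ satisfy a relation $\sum_ia_i\sigma_i=0$ with non-zero integers $a_i=O_K(1)$. For fixed $a_i$, H\"older's inequality and Lemma \ref{cube} give
\begin{align*}
\sum_{\sum a_i\sigma_i=0}\ \prod_{i=1}^ng(\sigma_i)=\int\prod_{i=1}^n\hat g(a_i\theta)\,d\theta&\le\|\hat g\|_n^n\\
&\le\Big(\sum_\sigma\rho_\sigma^{(n-1)/(n-7/6)}\Big)^{n-7/6}\le\eta^{1/6}\Lambda^{n-7/6}.
\end{align*}
This proves the lemma.
\end{proof}

\section{The limit for a given number of primes}\label{seclimit}
In this section $r$ and $w$ are fixed, and $N\to\infty$ along a sequence on which
$$\alpha\to\alpha_*\in[0,1],\qquad\lambda\to\lambda_*\in[\lambda_0,2],\qquad2^{k-\kappa}\to\xi\in(0,\infty).$$
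Then $k/\cL\to\lambda_*$, and $\beta-h$ converges.

\subsection{The limiting objects}
For $\alpha>0$ let
$$W_\alpha(n):=\alpha^{-2}\int_\R\phi(\Delta(n;x))\,dx,\qquad\text{and}\qquad W_0(n):=w\tau(n).$$
This is continuous in $\alpha\in[0,1]$, and satisfies $W_\alpha(n)\le w\tau(n)$ and $W_\alpha(np)\le2W_\alpha(n)$. So for any configuration the quantity
$$Z_T:=2^{-\nu(T)}W_{\alpha_*}\Big(r\prod_{t_i\le T}p(t_i)\Big)\le w\tau(r)$$
decreases to a limit $Z$ as $T\to\infty$. We also attach to a configuration the quantities $\mu$, $f$ and $Y$ of \eqref{defY}, taking $y_j=2e^{-t_j}$. If $\sum y_j$ diverges we put $Y=0$.

Let $\bP_\lambda$ be the law of the Poisson configuration of rate $\lambda$. Under $\bP_\lambda$, the $y_j$ form the process of the introduction. Let $\cF_T$ be the $\sigma$-algebra generated by the points in $[0,T]$.

Under $\bP_{\lambda_0}$, the walk $S$ is an oscillating martingale whose only jumps are $+\log2$. For $b,v>0$ put
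$$U_T:=(b-S(T))\one_{S\le b\text{ on }[0,T]},\qquad V_T:=\frac2{\log2}(v+S(T))\one_{S\ge-v\text{ on }[0,T]}.$$
Then $V_T$ is a stopped martingale. Also $U_T$ is the positive part of a stopped martingale which is at least $-\log2$. So $U_T$ is a submartingale, with mean between $b$ and $b+\log2$.

Consequently, on each $\cF_{T_0}$ the measures $U_T\bP_{\lambda_0}$ and $V_T\bP_{\lambda_0}$ have monotone limits as $T\to\infty$. By Kolmogorov's extension theorem these limits define finite non-zero measures $\bU_b^{\circ}$ and $\bV_v^{\circ}$. On $\cF_T$ we have $\bV_v^\circ=V_T\bP_{\lambda_0}$. On $\cF_T$ the measure $\bU_b^\circ-U_T\bP_{\lambda_0}$ is non-negative, and its mass tends to $0$ as $T\to\infty$.

We define a normalising factor $H$ and measures $\bU_b$, $\bV_v$ according to three cases.
\begin{itemize}
\item[(a)] If $\lambda_*>\lambda_0$, let $H=h$, $\bU_b=\bP_{\lambda_*}$ and $\bV_v=(\lambda_*\log2-1)^{-1}\one_{\inf S\ge-v}\bP_{\lambda_*}$.
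\item[(b)] If $\lambda_*=\lambda_0$ and $\alpha_*=0$, let $H=h$, $\bU_b=\bP_{\lambda_0}$ and $\bV_v=\bV_v^\circ$.
\item[(c)] If $\alpha_*>0$, let $H=1$, $\bU_b=\bU_b^\circ$ and $\bV_v=\bV_v^\circ$.
\end{itemize}
These measures are non-decreasing in $b$ and $v$. Let $\bU$ and $\bV$ be their limits as $b,v\to\infty$. They are countable sums of finite measures, so Tonelli's theorem applies to them. In case (a) we have $\bV=\bP_{\lambda_*}/(\lambda_*\log2-1)$.

\begin{prop}\label{limit}
The measure $\mu$ is absolutely continuous for $\bV$-almost every configuration, and
$$\frac LHR_k\longrightarrow\iint\big(1-e^{-\xi ZY}\big)\,d\bU\,d\bV,$$
where $Z$ is evaluated on the first configuration and $Y$ on the second.
\end{prop}

Fix $v>0$ so large that $b:=\beta+v\ge1$ for large $N$, and put
$$\bM_N:=\frac LH\,\one_{\oS\le b}\,\PP_k,\qquad\bM:=\bU_{b_*}\otimes\bV_v.$$
Here $b_*=\lim b$, which is only relevant in case (c). By \eqref{tail} and monotone convergence as $v\to\infty$, the limit in Proposition \ref{limit} will follow once we show that
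\begin{equation}\label{goal}
\mathcal I_N:=\int\one_{m\le N^2}\,\phi(\Delta(m;X))\,d\bM_N\longrightarrow\int\big(1-e^{-\xi ZY}\big)\,d\bM.
\end{equation}
In the rest of this section, implied constants may depend on $r,w,v$ and the sequence. They depend on the cut-off $T$ only where this is indicated. Note that $L\,\Xi(b)/H\ll1$ and $\alpha^2e^b\ll1$.

\subsection{The two ends of the walk}
Let $\Pi=\{t_i\}$ and $\Pi^*=\{\cL-t_i\}$, and let $S^*$ be the walk of $\Pi^*$. Up to a null set, $\oS\le b$ is equivalent to $S^*\ge-v$ on $[0,\cL]$.

\begin{lem}\label{ends}
For every $T$, the law of $(\Pi,\Pi^*)$ under $\bM_N$ converges to $\bM$ in total variation on $\cF_T\otimes\cF_T$.
\end{lem}
\begin{proof}
Let $d_T$ be the upper limit of the distance. It is non-decreasing in $T$, so it is enough to show that $d_T\to0$ as $T\to\infty$.

Let $j$ be the total number of points of $\Pi$ and $\Pi^*$ in $[0,T]$. On $\cF_T\otimes\cF_T$, the density of $\PP_k$ with respect to $\bP_{\lambda_*}\otimes\bP_{\lambda_*}$ is
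$$\one_{j\le k}\frac{k!}{(k-j)!\,(\lambda_*\cL)^j}\Big(1-\frac{2T}\cL\Big)^{k-j}e^{2\lambda_*T}.$$
It tends to $1$ pointwise and is $O_T(2^j)$.

In case (a) we have $L/H\to1/(\lambda_*\log2-1)$, and $S^*$ has positive drift. By Chernoff's bound at integer times, the probability that $S^*(t)<0$ for some $t\in[T,\cL]$ is exponentially small in $T$, uniformly for large $N$. The same holds under $\bP_{\lambda_*}$. Hence $d_T\to0$.

In cases (b) and (c), condition on the two ends. We need $S\le b$ and $S^*\ge-v$ on $[0,T]$. The other $k-j$ points then respect the barrier with the probability $q$ of Lemma \ref{barrier}, where $a=b-S(T)$ and $a'=v+S^*(T)$. We have $Lq/H\ll_T(j+1)^3$, which allows dominated convergence. For fixed ends, $k-j\sim L/\log2$ and $aa'=o(L)$, so
$$\frac LHq=(1+o(1))\frac{2aa'}{H\log2}+O\Big(\frac{a+a'}H\Big).$$

In case (b), the condition on $S$ eventually holds, $a/H\to1$ and $a'/H\to0$. The main term tends to $V_T$, and therefore $d_T\ll\bP_{\lambda_0}(S\ge-v\text{ on }[0,T])\to0$.

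In case (c), the main term tends to $U_TV_T$, with $b_*$ in place of $b$. As $U_T$ and $V_T$ have bounded means, the error term contributes
$$\ll\bP_{\lambda_0}(S\ge-v\text{ on }[0,T])+\bP_{\lambda_0}(S\le b_*\text{ on }[0,T]),$$
which tends to $0$. Again $d_T\to0$.
\end{proof}

\subsection{The medium primes}
Deleting a point and using Lemma \ref{occupation}, we find that for every $T\ge0$
\begin{equation}\label{smallsum}
\int\sum_{t_i<\cL-T}\frac{\log p_i}X\,d\bM_N\ll e^{-T}.
\end{equation}
Let $\Sigma_T$ be the sum of the $y_j<2e^{-T}$ attached to the second configuration, and let $\mu_T$ be the law of $\sum\epsilon_jy_j$ restricted to these $y_j$. By \eqref{smallsum} and Lemma \ref{ends}, $\int\Sigma_T\,d\bM\ll e^{-T}$.

Now take $T=\sum_{p\le z}1/p$ with $z>r$ large. Call a point \emph{small} if $t_i\le T$, \emph{large} if $t_i\ge\cL-T$, and \emph{medium} otherwise. Write $m=m_1m_2m_3$, where $m_1$ is $r$ times the product of the small primes, and $m_2$, $m_3$ are the products of the medium and the large primes. Let $J$ be the number of large points and $n=k-J-\nu(T)$ the number of medium points. Deleting two points shows that
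\begin{equation}\label{repeat}
\bM_N(p_i=p_j>z\text{ for some }i\ne j)\ll\sum_{p>z}p^{-2}\ll e^{-T}.
\end{equation}
Outside this event, $m_2m_3$ is squarefree and coprime to $m_1$.

\begin{lem}\label{collision}
Let $C(D)$ be the number of quadruples $(e,e',I,I')$ in which $e$ and $e'$ divide $m_1$, $I\ne I'$ are sets of medium indices, and $|\log(ep_I)-\log(e'p_{I'})|\le D$. Then
$$\int\alpha^22^{J-k}C(D)\,d\bM_N\ll(1+D)T^{-1/2}.$$
\end{lem}
\begin{proof}
Let $i$ be the index in the symmetric difference of $I$ and $I'$ for which $t_i$ is largest. Then $t_i\in(t-1,t]$ for some $t\in\{\cL-T,\cL-T-1,\dots\}$ with $t>T$. Fix $t$ and delete $t_i$.

The sets $I$ and $I'$ agree on the points beyond $t$. So there are $\ll4^{\nu(t)}2^{k-J-\nu(t)}$ choices for the rest of the quadruple. Each choice confines $\log p_i$ to two intervals of length $2D$. By \eqref{mertens}, it confines $t_i$ to a set of measure $\ll(1+D)e^{-t}$. The integral is therefore
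$$\ll(1+D)\,\alpha^2e^b\,\frac LH\sum_t\E_{k-1}\big[e^{S(t)-b};\oS\le b\big],$$
and Lemma \ref{occupation} completes the proof.
\end{proof}

Let $\mu^{(N)}$ be the uniform measure on the $2^n$ numbers $(\log p_I)/X$, where $I$ runs over the sets of medium indices. Put
$$g_N(x):=\phi(\Delta(m_1m_2;xX)),\qquad\Theta_N:=\Big(J,\ m_1,\ \mu^{(N)},\ \frac{\log m_1m_2}X,\ g_N\Big).$$
By Lemma \ref{ends}, and by \eqref{smallsum} with larger values of $T$, the first four coordinates of $\Theta_N$ converge in law to $(J,m_1,\mu_T,\Sigma_T)$ under $\bM$. The last coordinate lies in the set of measurable functions $\R\to[0,1]$, which is compact and metrisable in the weak-$*$ topology. So, along a subsequence, $\Theta_N$ converges in law to some
$$\Theta=(J,m_1,\mu_T,\Sigma_T,\rho).$$
The total masses converge to a positive limit. After normalising them, Skorokhod's representation theorem lets us assume that $\Theta_N\to\Theta$ almost surely. In particular $J$ and $m_1$ are eventually constant. We keep the letter $\bM$ for the law of $\Theta$. The bounds below do not depend on the subsequence.

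\begin{lem}\label{rho}
Almost surely $\mu_T$ has a density $f_T$, and $\rho\le\xi2^{-J}Z_Tf_T$ almost everywhere. Moreover,
$$\int\min\Big(1,\ 2^J\!\int_\R(\xi2^{-J}Z_Tf_T-\rho)\Big)d\bM\ll T^{-1/2},\qquad\int\Big(2^J\!\int_\R\rho^2\Big)d\bM\ll T^{-1/2}.$$
\end{lem}
\begin{proof}
For a measure $\mu'$ let $E_\eps(\mu'):=\eps^{-1}(\mu'\otimes\mu')(|x-x'|<\eps)$. This is lower semicontinuous under weak convergence, and it is at least $\|\mu'*\eps^{-1}\one_{[0,\eps]}\|_2^2$. As soon as $\log m_1\le\eps X$, we have
$$\eps E_\eps(\mu^{(N)})\le2^{-n}+4^{-n}\tau(m_1)^{-2}C(2\eps X).$$
Multiply by $\eps^{-1}\tau(m_1)^24^{-\nu(T)}2^{-J}$. The first term on the right tends to $0$. The second becomes $\eps^{-1}2^{J-2k}C(2\eps X)$, where $2^{-k}\asymp\alpha^2/X$. We apply Lemma \ref{collision} and Fatou's lemma, first as $N\to\infty$ and then as $\eps\to0$. It follows that $\mu_T$ has a density $f_T\in L^2$, with
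\begin{equation}\label{L2}
\int\tau(m_1)^24^{-\nu(T)}2^{-J}\|f_T\|_2^2\,d\bM\ll T^{-1/2}.
\end{equation}

Next let $\phi_I(x):=\phi(\Delta(m_1;xX-\log p_I))$ and $\tilde g_N:=\sum_I\phi_I$. By subadditivity, $g_N\le\tilde g_N$. The measure $\tilde g_N\,dx$ is the convolution of $\mu^{(N)}$ with a measure supported in $[0,(w+\log m_1)/X]$, of mass
$$2^n\alpha^2W_\alpha(m_1)/X=2^{k-\kappa}2^{-J}2^{-\nu(T)}W_\alpha(m_1).$$
So $\tilde g_N\,dx$ converges weakly to $\xi2^{-J}Z_T\mu_T$. This gives $\rho\le\xi2^{-J}Z_Tf_T$. Since $Z_T\le w\tau(m_1)2^{-\nu(T)}$, the bound for $\rho^2$ now follows from \eqref{L2}.

Outside the event in \eqref{repeat} we have $g_N=1-\prod_I(1-\phi_I)$. Hence $\tilde g_N-g_N\le\sum_{I\ne I'}\phi_I\phi_{I'}$, and by $\phi(j)\le\alpha^2j$,
$$2^J\int_\R(\tilde g_N-g_N)\le\frac{2^J\alpha^4w\,C(w)}X\ll\alpha^22^{J-k}C(w).$$
Total mass is lower semicontinuous under vague convergence of non-negative measures. So the remaining bound follows from Lemma \ref{collision}, \eqref{repeat} and Fatou's lemma.
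\end{proof}
Since $\mu$ is a convolution of $\mu_T$ with another measure, and $v$ is arbitrarily large, this proves the first assertion of Proposition \ref{limit}.

\subsection{The large primes}
Let $y=(y_1,\dots,y_J)$ list, in decreasing order, the numbers $2e^{t_i-\cL}$ attached to the large points. Condition on the small and medium points. Under $\bM_N$, the numbers $\cL-t_i$ for the large points are then uniform in $[0,T]$, subject only to $S^*\ge-v$ on $[0,T]$. So $y$ has a bounded conditional density $\psi_{J,T}$, which does not depend on $N$.

We adjoin $y$ to $\Theta$, with this conditional density. Then $(m_1,y,\mu_T,\Sigma_T)$ has the same law as under $\bU_{b_*}\otimes\bV_v$. Let $\Lambda$ and $\eta$ be defined from $\rho$ and $y$ as in Lemma \ref{poisson}, with $\Lambda=\eta=0$ if $J=0$.

\begin{lem}\label{intensity}
We have $f(1)<\infty$ almost surely. As $T\to\infty$, both $\eta$ and $\Lambda-\xi Z_Tf(1)$ tend to $0$ in $\bM$-measure.
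\end{lem}
\begin{proof}
We have $\mu=2^{-J}\sum_\sigma\delta_{\sigma\cdot y}*\mu_T$. For $\sigma\ne0$, the form $\sigma\cdot y$ has a density given $\Theta$. By Lebesgue's differentiation theorem, almost surely on the event $\Sigma_T<1$,
$$f(1)=2^{-J}\sum_{\sigma\ne0}f_T(1-\sigma\cdot y)<\infty.$$
The complement of this event has measure $O(e^{-T})$, which gives the first assertion.

Let $e_T$ be either $\xi2^{-J}Z_Tf_T-\rho$ or $\rho^2$. It is non-negative, determined by $\Theta$ and supported in $[0,\Sigma_T]$. By Lemma \ref{rho}, $2^J\int e_T\to0$ in measure. It suffices to show that $\sum_{\sigma\ne0}e_T(1-\sigma\cdot y)\to0$ in measure.

Fix $T_0$, and let $J_0$ be the number of $y_j\ge2e^{-T_0}$. Choosing $T_0$ and then $K_0$ large, we have $\Sigma_{T_0}<1$ and $J_0\le K_0$ outside a set of arbitrarily small measure, uniformly in $T>T_0$. Condition on $\Theta$ and on the $y_j$ with $j>J_0$. The first $J_0$ coordinates of $y$ then have density $\psi_{J_0,T_0}$.

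If $\sigma$ vanishes on these coordinates, its term is zero, because $\sigma\cdot y+\Sigma_T\le\Sigma_{T_0}<1$. For every other $\sigma$, the form $\sigma\cdot y$ has conditional density $O_{T_0,K_0}(1)$. So the conditional mean of the sum is $O_{T_0,K_0}(2^J\int e_T)$, and Markov's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{goal}]
The sequence $\mathcal I_N$ is bounded, so we may assume that it converges, say to $\mathcal I$. Fix $T$ as above, and let $x_j$ be $(\log p)/X$ for the large prime $p$ corresponding to $y_j$. Outside the event in \eqref{repeat},
$$1-\phi(\Delta(m;X))=\prod_{\sigma\in\{0,1\}^J}\big(1-g_N(1-\sigma\cdot x)\big).$$
By \eqref{quantile}, $x_j=y_j+O_T(X^{-10})$. The step function $g_N$ has $O(2^k)=O(X^3)$ jumps, $y$ has a bounded density, and $J$ is tight. So, outside a set of measure $o(1)$, we may replace $x$ by $y$ both in this product and in the condition $m\le N^2$.

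When $\Sigma_T<1$, we have $g_N(1)=0$ for large $N$, so the factor with $\sigma=0$ equals $1$. We apply Lemma \ref{poisson} along $\Theta_N\to\Theta$, with $\psi=\psi_{J,T}\one_{\Sigma_T+y_1+\dots+y_J\le2}$, and then Fatou's lemma. For every $K$ this gives
$$\Big|\mathcal I-\int\one_{\Sigma_T+y_1+\dots+y_J\le2}\,(1-e^{-\Lambda})\,d\bM\Big|\le\int\eps_K(\Lambda,\eta)\,d\bM+O(e^{-T}).$$
Let $T\to\infty$, and recall that $Z_T\to Z$. By Lemma \ref{intensity},
$$\Big|\mathcal I-\int(1-e^{-\xi ZY})\,d\bM\Big|\le\int\min\Big(1,\frac{2(\xi Zf(1))^K}{K!}\Big)d\bM.$$
The right-hand side tends to $0$ as $K\to\infty$. This proves \eqref{goal}, and with it Proposition \ref{limit}.
\end{proof}

\section{The dense range}\label{secdense}
In this section we prove parts (ii) and (iii) of Theorem \ref{main}.

\subsection{The constants}
With the notation of Section \ref{seclimit}, and with $s_\ell$ defined using $\lambda_*$, put
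$$\mathcal U(s):=e^{\lambda_*c_0}\Big\langle\int Z^s\,d\bU\Big\rangle,\qquad\mathcal V(s):=\int Y^s\,d\bV.$$
\begin{lem}\label{smallconstant}
If $\alpha_*=0$, then $\mathcal U(s_\ell)=e^{\gamma\lambda_*}\Gamma(1+s_\ell)\mathfrak S(s_\ell)$.
\end{lem}
\begin{proof}
Let $s=s_\ell$, so that $2^s=\lambda_*$, and let $T=\sum_{p\le z}1/p$. Then
$$\bE_{\lambda_*}[Z_T^s]=w^se^{-\lambda_*T}\sum_{j\ge0}\frac1{j!}\sum_{p_1,\dots,p_j\le z}\frac{\tau(rp_1\cdots p_j)^s}{p_1\cdots p_j}.$$
Sum this with weight $c(r)/r$ over the $r$ with no prime factor above $z$. By \eqref{identity} we get $w^se^{-\lambda_*T}\prod_{p\le z}\sum_j(j+1)^sp^{-j}$. Mertens' formula gives $e^{c_0-T}\sim e^\gamma\prod_{p\le z}(1-1/p)$. We integrate over $w$ and let $z\to\infty$, using $Z_T\le w\tau(r)$ for dominated convergence.
\end{proof}
\begin{lem}\label{largeconstant}
For $\lambda_0<\lambda\le2$ we have $\bE_\lambda[Y]>0$. Moreover, $\bE_2[Y]\ge e^{-2\gamma}/4$.
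\end{lem}
\begin{proof}
Let $\mu^{[j]}$ and $f^{[j]}$ be defined like $\mu$ and $f$, with $y_j$ omitted. Then $x\,\mu(dx)=\frac12\sum_jy_j(\delta_{y_j}*\mu^{[j]})(dx)$. By Fatou's lemma, $f(1)\ge\frac12\sum_jy_jf^{[j]}(1-y_j)$. Mecke's formula for Poisson processes now gives
$$\bE_\lambda[Y]\ge\frac\lambda2\,\bE_\lambda\Big[\int_0^1f(x)\one_{\sum y_j-x\le1}\,dx\Big]=\frac\lambda2\,\PP\Big(\sum\epsilon_jy_j\le1,\ \sum(1-\epsilon_j)y_j\le1\Big),$$
since $\mu$ is absolutely continuous by Proposition \ref{limit}. The last two sums are independent, and each is the sum of a Poisson process of intensity $\lambda\,dy/(2y)$ on $(0,2)$. So the probability is positive. For $\lambda=2$, each sum is twice a Dickman variable, whose density on $[0,1]$ is $e^{-\gamma}$. The probability is then $(e^{-\gamma}/2)^2$.
\end{proof}

\subsection{The sum over $k$}
Suppose that $\alpha\to\alpha_*$, $\lambda\to\lambda_*<2$ and $\kappa-\lfloor\kappa\rfloor\to\theta$. By Stirling's formula and \eqref{quantile},
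$$\frac{\cL^\kappa}{2X\,\Gamma(\kappa+1)}\sim\frac{2^{\lambda_*-1}e^{\lambda_*c_0}}{\sqrt{2\pi\lambda_*L}}X^{-Q(\lambda)}.$$
Since $Q(2)<1/2$, the error term in \eqref{master} is negligible.

Write $k=\lfloor\kappa\rfloor+j$. The ratio of $\cL^k/k!$ to $\cL^\kappa/\Gamma(\kappa+1)$ is always $\ll(\kappa/\cL)^{\kappa-k}$. For fixed $j$ it tends to $\lambda_*^{\theta-j}$. As $1<\lambda_*<2$, the bound \eqref{dominate} allows dominated convergence in $j$, $r$ and $w$. Proposition \ref{limit} then gives
\begin{equation}\label{densesum}
\frac{X^{Q(\lambda)}L^{3/2}}{HN^2}\,\cE\longrightarrow\frac{2^{\lambda_*-1}e^{\lambda_*c_0}}{\sqrt{2\pi\lambda_*}}\Big\langle\iint\Psi(ZY)\,d\bU\,d\bV\Big\rangle<\infty,
\end{equation}
where
$$\Psi(x):=\sum_{j\in\Z}\lambda_*^{\theta-j}\big(1-\exp(-2^{j-\theta}x)\big)=-\frac1{\log2}\sum_{\ell\in\Z}\Gamma(-s_\ell)x^{s_\ell}e^{-2\pi i\ell\theta}.$$
The second expression follows from Poisson summation and the formula $\int_0^\infty(1-e^{-t})t^{-s-1}dt=-\Gamma(-s)$, valid for $0<\Re s<1$. The first shows that $\Psi(x)\asymp x^{s_0}$. So the limit in \eqref{densesum} has the order of $\mathcal U(s_0)\mathcal V(s_0)$, where $0\cdot\infty=0$.

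We claim that both factors are positive, and hence finite. In case (c), \eqref{mono} gives $\cE(\alpha)\ge\alpha^2\cE(1)=\alpha^2M(N)+O(N)$. The limit is then positive by Proposition \ref{ford}, so both factors are positive. In cases (a) and (b), $\mathcal U(s_0)>0$ by Lemma \ref{smallconstant}. In case (a), $\mathcal V(s_0)>0$ by Lemma \ref{largeconstant}. In case (b), $\mathcal V$ is the same as in case (c). This proves the claim.

We may therefore integrate the Fourier series term by term. The limit in \eqref{densesum} is the positive number
\begin{equation}\label{constant}
\mathcal C(\alpha_*,\lambda_*,\theta):=-\frac{2^{\lambda_*-1}}{\sqrt{2\pi\lambda_*}\,\log2}\sum_{\ell\in\Z}\Gamma(-s_\ell)\,\mathcal U(s_\ell)\,\mathcal V(s_\ell)\,e^{-2\pi i\ell\theta}.
\end{equation}
In case (c) we have $X^{-Q(\lambda)}\sim\alpha^{2s_0}X^{-\delta}$. Accordingly we define
$$F(\lambda,\theta):=\mathcal C(0,\lambda,\theta),\qquad G(\alpha,\theta):=\alpha^{2\log\lambda_0/\log2}\,\mathcal C\Big(\alpha,\lambda_0,\theta-\frac{\log\alpha^2}{\log2}\Big).$$
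Formula \eqref{formulaF} follows from Lemma \ref{smallconstant} and $-\Gamma(-s)\Gamma(1+s)=\pi/\sin\pi s$.

It remains to check continuity. Let $(\lambda_j,\theta_j)\to(\lambda_*,\theta)$ in the domain of $F$. Every point of this domain is the limit of $(\lambda,\kappa\bmod1)$ along some sequence with $\alpha\to0$. So we can choose $N_j>j$ and $\alpha_j<1/j$ such that $(\lambda,\kappa\bmod1)$ is within $1/j$ of $(\lambda_j,\theta_j)$, and the left-hand side of \eqref{densesum} is within $1/j$ of $F(\lambda_j,\theta_j)$. Applying \eqref{densesum} to the sequence $(N_j,\alpha_j)$, we get $F(\lambda_j,\theta_j)\to F(\lambda_*,\theta)$. The same argument works for $G$.

Parts (ii) and (iii) now follow by passing to subsequences along which the parameters converge.

\section{The sparse range}
We finally prove part (i). Let $\pi_k:=e^{-2L}(2L)^k/k!$ and $\cP:=\sum_{k\le\kappa}\pi_k$. We must show that $\cE\sim\alpha^2N^2\cP/2$.

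We may assume that $\lambda\to2$. Indeed, the result for $\kappa=2L+L^{2/3}$ says that $\cE\sim\alpha^2N^2/2$, and \eqref{mono} extends this to all larger $\kappa$.

When $\lambda\to2$, we have $\cP=X^{-o(1)}$ and $\alpha^2=X^{1-\log4+o(1)}$. Also $\pi_k=o(\cP)$ for $k=\kappa+O(1)$, because $\pi_{k-1}/\pi_k=k/(2L)$. Consequently, all but a proportion $o(1)$ of the sum $\cP$ comes from values of $k$ with
\begin{equation}\label{typical}
k/L\to2,\qquad\kappa-k\to+\infty.
\end{equation}

\subsection{The lower bound}
Let $k$ satisfy \eqref{typical}. Fix $\xi>0$ and define $\alpha'$ by $\alpha'^22^k/X=\xi$. For large $N$ we have $\alpha<\alpha'<1$. Since $\phi/\alpha^2$ is non-increasing in $\alpha$,
$$2^{\kappa-k}R_k\ge R_k'/\xi,$$
where $R_k'$ is defined with $\alpha'$ in place of $\alpha$. By case (a) of Proposition \ref{limit}, $R_k'$ tends to the mean of $1-e^{-\xi ZY}$ under $\bP_2\otimes\bP_2$.

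Let $\xi\to0$, and apply Fatou's lemma in $r$ and $w$. Since $\mathfrak S(1)=1$, Lemmas \ref{smallconstant} and \ref{largeconstant} give
$$\liminf2^{\kappa-k}\langle R_k\rangle\ge e^{-2c_0}\,\mathcal U(1)\,\bE_2[Y]\ge e^{-2c_0}/4.$$
Also $\cL^k\sim4e^{2c_0}L^k$. So the $k$-th term of \eqref{master} is at least $(1+o(1))\alpha^2N^2\pi_k/2$. This holds along every sequence satisfying \eqref{typical}. Summing over $k$, we get $\cE\ge(1+o(1))\alpha^2N^2\cP/2$.

\subsection{The upper bound}
From $\phi(j)\le\min(1,\alpha^2j)$ we have
$$\cE\le\frac{\alpha^2}2\#\{(a,b)\in[N]^2:\omega(ab)\le\kappa\}+\#\{n\le N^2:\omega(n)>\kappa\}.$$
By \eqref{HR}, the last term is
$$\ll\frac{N^2}{X}\frac{L^{\lfloor\kappa\rfloor}}{\lfloor\kappa\rfloor!}\asymp\alpha^2N^2\pi_{\lfloor\kappa\rfloor}=o(\alpha^2N^2\cP).$$

For the first term, let $\mathcal N(x,t)$ be the number of pairs $a,b\le x$ with $\omega(a)+\omega(b)\le t$. By \eqref{HR}, $\mathcal N(x,\kappa)\ll x^2\cP$ for $\sqrt N\le x\le N$. Fix a large $K$. If $d=\gcd(a,b)$, then $\omega(a/d)+\omega(b/d)\le\omega(ab)$. So the number of pairs with $\omega(ab)\le\kappa$ and $d>K$ is
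$$\ll\sum_{K<d\le\sqrt N}\mathcal N(N/d,\kappa)+N^{3/2}\ll\frac{N^2\cP}K+N^{3/2}.$$

The number of such pairs with $d\le K$ is at most $\mathcal N(N,\kappa+K)$. For fixed $\eps>0$, the pairs for which $\omega(a)$ or $\omega(b)$ differs from $L$ by more than $\eps L$ number $O(N^2X^{-c})$, with $c=c(\eps)>0$. This is $o(N^2\cP)$. The Sathe--Selberg theorem therefore gives
$$\mathcal N(N,\kappa+K)\sim N^2\sum_{k\le\kappa+K-2}\pi_k\sim N^2\cP.$$
Letting $K\to\infty$, we obtain $\cE\le(1+o(1))\alpha^2N^2\cP/2$. This completes the proof of Theorem \ref{main}.

\end{document}
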